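\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=24mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\OO}{\mathcal O}
\newcommand{\oo}{\mathfrak o}
\newcommand{\BB}{\mathcal B}
\newcommand{\WW}{\mathcal W}
\newcommand{\sM}{\mathsf M}
\newcommand{\sD}{\mathsf D}
\newcommand{\sN}{\mathsf N}
\newcommand{\hgt}{\operatorname{ht}}

\title[A sub-Weyl bound for Hecke $L$-functions]{Square-Root Cancellation on
Lattices and a Hybrid Sub-Weyl Bound for Hecke $L$-Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\chi$ be a unitary Hecke character of any number field, with analytic
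conductor $C(\chi)$, and let $r(\chi)$ be the norm of the radical of its finite
conductor. We prove that $L(1/2,\chi)\ll r(\chi)^{\kappa}C(\chi)^{3/20+\varepsilon}$,
where $\kappa$ depends only on the field and on $\varepsilon$. Thus the exponent
$3/20$, the conjectural limit of the Bombieri--Iwaniec method, holds jointly in
all archimedean parameters and for all sufficiently powerful conductors. The
proof combines Poisson summation with decoupling for the quartic moment curve
over every completion of the field. These give square-root cancellation in
$L^{20}$ on a space of affine lattices, which replaces both spacing problems.
\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a number field of degree $n$, and let $\chi$ be a unitary character
of its idele class group, with conductor $\mathfrak f$. Write
$\chi_v(x)=x^{it_v}$ for $x>0$ at a real place, and
$\chi_v(z)=(z/|z|)^{k_v}|z|^{2it_v}$ at a complex place. Put
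\[
 C(\chi)=\mathrm N\mathfrak f\prod_{v\text{ real}}(1+|t_v|)
 \prod_{v\text{ complex}}(1+|t_v|+|k_v|)^2,\qquad
 r(\chi)=\prod_{\mathfrak p\mid\mathfrak f}\mathrm N\mathfrak p .
\]
Since $L(1/2+it,\chi)=L(1/2,\chi|\cdot|^{it})$, central values account for the
whole critical line. The Lindel\"of hypothesis predicts that
\begin{equation}\label{eq:lindelof}
 L(1/2,\chi)\ll_{K,\varepsilon}C(\chi)^{\theta+\varepsilon}
\end{equation}
holds with $\theta=0$. Convexity gives $\theta=1/4$, and Weyl differencing, where
it applies, gives $\theta=1/6$. We prove the following.

\begin{theorem}\label{thm:main}
For every number field $K$ and every $\varepsilon>0$ there is
$\kappa=\kappa(K,\varepsilon)$ such that
\[
 L(1/2,\chi)\ll_{K,\varepsilon} r(\chi)^{\kappa}\,C(\chi)^{3/20+\varepsilon}
\]
for all unitary Hecke characters $\chi$ of $K$.
\end{theorem}

Petrow and Young \cite{PY} proved \eqref{eq:lindelof} with $\theta=1/6$ for all
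Dirichlet characters. For a modulus $q=p^j$, Mili\'cevi\'c \cite{Mil} reached an
exponent close to $0.1645$ by a $p$-adic van der Corput method, at the cost of a
fixed power of $p$. Over a general field, Heath-Brown \cite{HB88} obtained
$\theta=1/6$ for the Dedekind zeta function, and S\"ohne \cite{Sohne} extended his
work to Hecke characters. For the Riemann zeta function the method of Bombieri
and Iwaniec \cite{BI} goes further. It rests on two spacing problems. Bourgain
\cite{Bourgain} settled the first and obtained $\theta=13/84$. The conjectured
answer to the second would give $\theta=3/20$; see \cite{Huxley} for the method.
The zero-free half-plane $\operatorname{Re}s>7/8$ of \cite{OpenAI} gives only
$3/16$ by convexity.

Theorem~\ref{thm:main} attains $3/20$ at real, complex and finite places at once,
and it allows the ramified primes to vary. Call an ideal \emph{$k$-full} if each
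of its prime factors occurs with exponent at least $k$. For such a conductor
$r(\chi)\le C(\chi)^{1/k}$, so the next statements are special cases.

\begin{corollary}\label{cor:main}
Let $\varepsilon>0$.
\begin{enumerate}
\item There is $k=k(K,\varepsilon)$ such that \eqref{eq:lindelof} holds with
$\theta=3/20$ whenever $\mathfrak f$ is $k$-full. In particular, a primitive
Dirichlet character to a $k$-full modulus $q$ satisfies
\[
 L(1/2+it,\chi)\ll_\varepsilon\bigl(q(1+|t|)\bigr)^{3/20+\varepsilon}.
\]
\item $\zeta_K(1/2+it)\ll_{K,\varepsilon}(1+|t|)^{3n/20+\varepsilon}$.
\item If $f$ is a dihedral newform of fixed level, with weight or spectral
parameter $\tau$, then $L(1/2+it,f)\ll(1+|t|+|\tau|)^{3/10+\varepsilon}$.
\end{enumerate}
\end{corollary}

Our starting point is local square-root cancellation for curves in $\mathbb R^4$,
as studied by Bourgain and by Fang, Fang, Guo and He \cite{FFGH}. They average
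over a box of coefficients and treat moments up to the twelfth. We keep the
summand fixed and average over the lattice of summation instead. The affine
symplectic group preserves this average. On an arc of any length, it multiplies
the wave packets of the sum by an essentially arbitrary quartic phase of moderate
size. Decoupling can therefore be used at every scale with its full exponent $20$
(Proposition~\ref{prop:sqrt}). The sum is essentially constant on a set of
lattices of measure $C(\chi)^{-3}$, and this produces the exponent $3/20$.

Several ideas come from earlier work. Theta sums as functions on a homogeneous
space are due to Weil \cite{Weil}; see also Marklof \cite{Marklof}. The use of
torus periods goes back to Tate \cite{Tate} and, for subconvexity, to Venkatesh
\cite{Venkatesh}. Flaminio, Forni and Tanis \cite{FFT} bound a twisted orbit
integral by thickening the orbit. Passing from a mean value to a single sum is
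Vinogradov's idea; compare \cite{HB17}. The proof of Proposition~\ref{prop:dec}
is that of Guo, Li, Yung and Zorin-Kranich \cite{GLYZ}, which builds on Wooley
\cite{Wooley}. We include it because we need uniformity in the finite place.

We do not get below $3/20$ in any case. We do not compute $\kappa$, and the
theorem gives nothing new in the conductor aspect when $\mathfrak f$ is
squarefree.

\medskip

Section~2 attaches a theta sum to each affine lattice and bounds the terms that
lie in the cusp. Section~3 contains the decoupling inequality and computes the
action of the group on a rescaled wave packet. Section~4 proves the $L^{20}$
estimate, and Section~5 deduces Theorem~\ref{thm:main}.

\medskip

\noindent{\bf Notations.}
Fix a finite set $S_0$ of places of $K$ that contains the archimedean places and
those dividing $2$ or the different. Take it so large that the $S_0$-integers
form a principal ideal domain, and let $S=S_0\cup\{v:v\mid\mathfrak f\}$. For
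finite $v$, let $\oo_v$ be the valuation ring and $q_v$ the size of the residue
field. For archimedean $v$ put $q_v=2$. Then
\[
 R=\prod_{v\in S}q_v\ll_K r(\chi).
\]
We write $|\cdot|_v$ for the module of $K_v$, which is the square of the usual
absolute value if $K_v=\mathbb C$. Diameters are measured by $|\cdot|_v$.

Fix $0<\delta<1/20$. For quantities attached to one place $v$, the relation
$A\lesssim B$ means $A\le q_v^{c}B$. Otherwise it means $A\le R^cB$, so local
inequalities may be multiplied over $S$. The constant $c$ may depend on $K$, on
$\delta$, on an arbitrarily large exponent $N$, and on the class $\BB$ defined
below, but never on $\chi$ or $v$. We write $A\sim B$ if $A\lesssim B\lesssim A$.
In an exponent $O(\delta)$ the constant depends only on $n$.

\section{Poisson summation and cusp terms}

Let $K_S=\prod_{v\in S}K_v$ and $|x|=\prod_v|x_v|_v$. The $S$-integers
$\OO\subset K_S$ form a principal ideal domain. Let $\psi=\prod_v\psi_v$ be Tate's
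additive character. We use the self-dual measure and put
$\widehat\phi(\xi)=\int\phi(x)\psi(-x\xi)\,dx$. The lattice $\OO$ is its own
annihilator, so $\sum_{\OO}\phi=\sum_{\OO}\widehat\phi$ for $\phi$ in the
Schwartz--Bruhat space $\mathcal S(K_S)$. Every nonzero $a\in\OO$ has $|a|\ge1$.
Subdividing a box in one archimedean coordinate, we get
\begin{equation}\label{eq:count}
 \#\{a\in\OO:\ |a-z_v|_v\le r_v\text{ for all }v\in S\}\lesssim1+\prod_vr_v .
\end{equation}

Let $G=\mathrm{SL}_2\ltimes\mathbb G_a^2$ act on the plane, and let
\[
 X=\{g\OO^2:\ g\in G(K_S)\}=G(K_S)/G(\OO)
\]
be the space of affine lattices. We use the product Haar measure that gives each
$G(\oo_v)$ mass one. By strong approximation, $X$ has the same volume as
$G(K_\infty)/G(\OO_K)$. This volume is finite and independent of $S$.

The Wigner transform of $\phi\in\mathcal S(K_S)$ is
\[
 \WW_\phi(x,\xi)=\int_{K_S}\phi(x+z/2)\overline{\phi(x-z/2)}\,\psi(-z\xi)\,dz
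 =\WW_{\widehat\phi}(\xi,-x).
\]
We pair three kinds of operators $U$ with elements $g_U\in G(K_S)$:
\[
\begin{array}{ll}
 \sM_P\phi(x)=\psi(P(x))\phi(x),\quad \deg P\le2,\qquad
   &(x,\xi)\mapsto(x,\xi+P'(x)),\\[2pt]
 \sD_{a,c}\phi(x)=|a|^{-1/2}\phi((x-c)/a),
   &(x,\xi)\mapsto(ax+c,\xi/a),\\[2pt]
 \widehat{\sN_b\phi}(\xi)=\psi(b\xi^2)\widehat\phi(\xi),
   &(x,\xi)\mapsto(x-2b\xi,\xi).
\end{array}
\]
Let $\mathcal U$ be the group generated by these pairs $(U,g_U)$. The map
$U\mapsto g_U$ is onto $G(K_S)$. A change of variables for each generator shows
that $\WW_{U\phi}=\WW_\phi\circ g_U^{-1}$.

\begin{lemma}\label{lem:theta}
For $\Lambda\in X$, the quantity
$[\phi]_\Lambda=\bigl(\sum_{p\in\Lambda}\WW_\phi(p)\bigr)^{1/2}$ is the absolute
value of a linear functional of $\phi$. Moreover,
\[
 [\phi]_{\OO^2}=\Bigl|\sum_{a\in\OO}\phi(a)\Bigr|,\qquad
 [U\phi]_{g_U\Lambda}=[\phi]_\Lambda\quad(U\in\mathcal U).
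\]
\end{lemma}

\begin{proof}
Since $2\in\OO^\times$, Poisson summation in $z$ gives
\[
 \Bigl|\sum_{a\in\OO}\phi(a)\Bigr|^2
 =\sum_{x,z\in\OO}\phi(x+z/2)\overline{\phi(x-z/2)}=\sum_{p\in\OO^2}\WW_\phi(p).
\]
The rest follows from the covariance of $\WW$. In particular
$[\phi]_\Lambda=|\sum_\OO U^{-1}\phi|$ if $\Lambda=g_U\OO^2$.
\end{proof}

For $e\in K_S^2$ let $|e|_v$ be the Euclidean norm, its square, or the maximum
norm, according as $v$ is real, complex or finite. Then
$|e\wedge e'|_v\le|e|_v|e'|_v$. Put $\|e\|=\prod_v|e|_v$, and define the height
\[
 \hgt(\Lambda)=\sup\{\|e\|^{-1}:\ 0\ne e\in\Lambda-\Lambda\}.
\]
It is finite, and by Minkowski's theorem it is bounded below in terms of $K$.
Wedge products of vectors of $\Lambda-\Lambda$ lie in $\OO$. Hence all vectors
with $\|e\|<1$ are multiples of one primitive vector $e_0$. If
$\hgt(\Lambda)>1$, it follows that $\hgt(g\Lambda)=\|ge_0\|^{-1}$ for $g$ near
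the identity, where $g$ acts on $e_0$ through its linear part.

In order to cut off in height, we let the test function depend on the lattice. A
\emph{symbol} is a measurable map $w:X\to\mathcal S(K_S)$. Write
$[w]_\Lambda=[w(\Lambda)]_\Lambda$, and put
\[
 \|w\|_{20}=\Bigl(\int_X[w]_\Lambda^{20}\,d\Lambda\Bigr)^{1/20},\qquad
 (U\cdot w)(\Lambda)=U\bigl(w(g_U^{-1}\Lambda)\bigr).
\]
By Lemma~\ref{lem:theta}, $\|\cdot\|_{20}$ is a seminorm and
\begin{equation}\label{eq:invariance}
 [U\cdot w]_{\Lambda}=[w]_{g_U^{-1}\Lambda},\qquad\|U\cdot w\|_{20}=\|w\|_{20}.
\end{equation}

Fix a large $c_0=c_0(K)$. Let $\mathcal S_0\subset\mathcal S(K_S)$ consist of the
functions which, in each finite coordinate, are supported in $\oo_v$ and are
invariant under translations of size at most $q_v^{-c_0}$. On $\mathcal S_0$ we
use the archimedean Schwartz seminorms, with a supremum over the finite
coordinates. A \emph{class} $\BB$ is a list of constants. It consists of a number
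$B\ge1$ and of a bound for each pair formed by such a seminorm and an element
$\mathcal D$ of the enveloping algebra of $G(K_\infty)$. For $H\ge1$, let
$\BB(H)$ be the set of symbols $w:X\to\mathcal S_0$ such that
\begin{itemize}
\item $w$ is invariant under $G(\oo_v)$ for every finite $v\in S$;
\item $w$ is smooth along $G(K_\infty)$, and every $\mathcal Dw(\Lambda)$ obeys
the listed bounds;
\item $w(\Lambda)=0$ unless $H/B\le\hgt(\Lambda)\le BH$.
\end{itemize}
This set is stable under multiplication by scalars of modulus one.

We next define the wave packets. Let $\Omega_v=1+p^2\oo_v$ if $v$ lies over the
prime $p$. If $v$ is archimedean, let $\Omega_v$ be the ball of usual radius
$1/10$ about $1$. The logarithm identifies $\Omega_v$ with a neighbourhood of
$0$, so there is $T=(T_v)\in K_S$ with
\begin{equation}\label{eq:postnikov}
 \chi_v(x)=\psi_v(T_v\log x)\qquad(x\in\Omega_v).
\end{equation}
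We take $T_v=0$ if $\chi_v$ is trivial on $\Omega_v$. Put
\[
 L_v=\max(1,|T_v|_v)^{1/3},\qquad L=\prod_vL_v,\qquad C=L^3\lesssim C(\chi).
\]
Choose $\eta_v$ with $|\eta_v|_v\sim L_v^{-1}$. We require $\eta_v\in p^2\oo_v$
at a finite place, and $0<\eta_v\le1/100$ at an archimedean place. In the finite
case, let $Y_v\subset\Omega_v$ be a set of representatives modulo $\eta_v\oo_v$.
Otherwise let $Y_v$ be the intersection of $\Omega_v$ with $1+\eta_v\mathbb Z$ or
$1+\eta_v\mathbb Z[i]$. For $y\in Y=\prod_vY_v$ put
\[
 U_y=\sM_{P_y}\sD_{\eta,y},\qquad
 P_y(x)=\frac{T(x-y)}{y}-\frac{T(x-y)^2}{2y^2},\qquad g_y=g_{U_y}.
\]
Then $g_y(0)=(y,T/y)$, and the linear part of $g_y^{-1}$ is
\begin{equation}\label{eq:frame}
 e=(e_1,e_2)\longmapsto\bigl(e_1/\eta,\ E(y)\bigr),\qquad
 E(y)=\eta\,(e_2+Te_1/y^2).
\end{equation}
We denote the norms of this image by $|e|_{y,v}$ and $\|e\|_y$.

Let $\ell=(\ell_v)$ with $1\le\ell_v\le L_v$, and write $|\ell|=\prod_v\ell_v$. A
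\emph{block of size $\ell$} is a set $I=\prod_vI_v\subset Y$ in which $I_v$ has
diameter at most $\ell_v|\eta_v|_v$. Thus $\#I\lesssim|\ell|$. A \emph{packet sum
of type $\BB(H)$} on a set $I\subset Y$ is a symbol
\[
 F_I=\sum_{y\in I}U_y\cdot w_y,\qquad w_y\in\BB(H).
\]
A term at height $H$ can be as large as $H^{1/2}$. The next lemma shows that
large terms are sparse, so that a block of $H$ terms shows square-root
cancellation on every lattice.

\begin{lemma}\label{lem:cusp}
Let $F_I$ be a packet sum of type $\BB(H)$, and let $\Lambda\in X$.
\begin{enumerate}
\item Each term satisfies $[U_y\cdot w_y]_\Lambda\lesssim H^{1/2}$.
\item If $I$ is a block of size $\ell$ and $|\ell|\le H$, then
$[F_I]_\Lambda\lesssim C^{O(\delta)}H^{1/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Discard the $y$ for which $w_y(g_y^{-1}\Lambda)=0$. For each remaining $y$ there
is a primitive vector $e=e(y)\in\Lambda-\Lambda$ with $\|e\|_y\sim1/H$.

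Let $Z_v\ge1$ and $Z=\prod_vZ_v$, and consider the points $p\in\Lambda$ with
\begin{equation}\label{eq:near}
 |g_y^{-1}p|_v\le Z_v\qquad(v\in S).
\end{equation}
The numbers $e\wedge p$ lie in one coset of $\OO$. Put
$f(y)=e\wedge g_y(0)=Te_1/y-e_2y$. Then \eqref{eq:near} implies
\begin{equation}\label{eq:line}
 |e\wedge p-f(y)|_v\le Z_v|e|_{y,v}.
\end{equation}
By \eqref{eq:count}, $e\wedge p$ takes $\lesssim Z$ values. Points with the same
value differ by an element of $\OO e$, so there are $\lesssim ZH$ of them. Thus
\eqref{eq:near} has $\lesssim Z^2H$ solutions.

The Wigner transform of $w_y(g_y^{-1}\Lambda)$ is supported in $|p|_v\lesssim1$
at the finite places, and decays rapidly at the others. Dyadic summation gives
(1). From now on take $Z_v=C^\delta$ at the archimedean places, and take
$Z_v\lesssim1$ large enough to cover the support at the finite places. Call $y$
\emph{active} if \eqref{eq:near} has a solution. An inactive term is
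$\lesssim C^{-N}H^{1/2}$. It remains to show that $\lesssim C^{O(\delta)}$ points
of $I$ are active.

For any vector $e$ and any $y,y'\in I$, formula \eqref{eq:frame} gives
\begin{equation}\label{eq:Ediff}
 |E(y)-E(y')|_v\sim|\eta Te_1(y-y')|_v\lesssim\ell_v|e_1/\eta|_v ,
\end{equation}
because $|y+y'|_v\sim1$ and $|\eta^3T|_v\lesssim1$. Hence
$|e|_{y,v}\lesssim\ell_v|e|_{y',v}$, and therefore
\[
 |e(y)\wedge e(y')|\lesssim|\ell|H^{-2}\le H^{-1}.
\]
If one of these wedge products is nonzero, then $\#I\lesssim H\lesssim1$, and (2)
follows from (1). Otherwise the $e(y)$ differ by units, and we may take them all
equal to one vector $e$.

At each place $v$, sort the coordinates $y_v$ into groups. The group of the
\emph{first kind} consists of those with $|E(y)|_v\le|e_1/\eta|_v$; for it we put
$r_v=|e_1/\eta|_v$. The others are sorted into groups of the \emph{second kind}.
In each of these, $|E(y)|_v\sim r_v$ and $|E(y)-E(y')|_v\le q_v^{-c}r_v$, for
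some $r_v$ and a large constant $c$. In both cases $|e|_{y,v}\sim r_v$. As
$|e|_{y,v}$ varies by a factor $\lesssim L_v$, we need only
$\lesssim1+\log L_v\lesssim L_v^\delta$ groups. So we may fix one group at each
place, and then $\prod_vr_v\sim1/H$.

We have the identity
\begin{equation}\label{eq:fdiff}
 f(y)-f(y')=\frac{y'-y}{\eta}\Bigl(E(y)+\frac{\eta Te_1(y-y')}{y^2y'}\Bigr).
\end{equation}
By \eqref{eq:Ediff}, the bracket has size $\lesssim r_v$, and it has size
$\sim r_v$ in a group of the second kind. In particular
$|f(y)-f(y')|_v\lesssim\ell_vr_v$. By \eqref{eq:line} and \eqref{eq:count}, the
active $y$ give rise to only $\lesssim1+Z|\ell|/H\lesssim Z$ values of
$e\wedge p$.

Fix one value. The corresponding $y$ satisfy $|f(y)-f(y')|_v\lesssim Z_vr_v$. We
claim that this leaves $\lesssim Z_v$ choices for $y_v$. If $L_v=1$, this holds
because $\#Y_v\lesssim1$. In a group of the second kind, \eqref{eq:fdiff} gives
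$|y-y'|_v\lesssim Z_v|\eta|_v$. In the group of the first kind with $L_v>1$, the
second divided difference of $f$ is $Te_1/(yy'y'')$, which has size
$\sim r_v|\eta|_v^{-2}$. So among any three of the points, two are at distance
$\lesssim Z_v|\eta|_v$. This proves the claim. Altogether
$\lesssim L^\delta Z^2\lesssim C^{O(\delta)}$ points are active.
\end{proof}

\section{Decoupling and rescaling}

Put $\Gamma_d(t)=(t,t^2,\dots,t^d)$ and $p_d=d(d+1)$. We first recall the
archimedean decoupling theorem. Let $K_v$ be $\mathbb R$ or $\mathbb C$, and
partition $[-1,1]$ or $[-1,1]^2$ into intervals or squares $J$ of side $\rho$.
Suppose that $\widehat f_J$ is supported within Euclidean distance $O(\rho^4)$ of
$\Gamma_4(J)$. Then, for every $\varepsilon>0$,
\begin{equation}\label{eq:BDG}
 \Bigl\|\sum_Jf_J\Bigr\|_{L^{20}(K_v^4)}\ll_\varepsilon\rho^{-\varepsilon}
 \Bigl(\sum_J\|f_J\|_{L^{20}(K_v^4)}^2\Bigr)^{1/2}.
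\end{equation}
The real case is due to Bourgain, Demeter and Guth \cite{BDG}; see \cite{GLYZ}
for this formulation. The complex case is due to Schippa \cite{Schippa}.

Now let $v$ be finite. Write $q=q_v$ and $\oo=\oo_v$, and let $\varpi$ be a
uniformizer. A \emph{ball of level $a$} is a set $I=c+\varpi^a\oo\subset\oo$.
Let $h^{[j]}=h^{(j)}/j!$ denote a Taylor coefficient, and put
\[
 \Theta_I=\Gamma_d(c)+\sum_{j=1}^d\varpi^{ja}\oo\;\Gamma_d^{[j]}(c).
\]
The substitution $t\mapsto c+\varpi^at$ induces an affine bijection of $K_v^d$
that takes $\Theta_J$ to $\Theta_{c+\varpi^aJ}$. Also $\Theta_\oo=\oo^d$ for every
choice of centre. It follows that $\Theta_I$ does not depend on $c$, and that
$\Theta_J\subset\Theta_I$ for $J\subset I$.

\begin{proposition}\label{prop:dec}
Let $D(k)$ be the least constant such that
\[
 \Bigl\|\sum_Jf_J\Bigr\|_{p_d}\le D(k)\Bigl(\sum_J\|f_J\|_{p_d}^2\Bigr)^{1/2}
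\]
whenever $J$ runs over the balls of level $k$ and
$\operatorname{supp}\widehat f_J\subset\Theta_J$. Then
$D(k)\le q^{\varepsilon k+c}$, with $c=c(K,d,\varepsilon)$ independent of $v$.
\end{proposition}

\begin{proof}
After rescaling, we may assume that $\psi_v$ has conductor $\oo$. We use
induction on $d$; the case $d=1$ is Plancherel's theorem. Put $p=p_d$ and
\[
 \lambda=\limsup_{k\to\infty}k^{-1}\sup_v\log_qD(k)\le1/2,
\]
and suppose that $\lambda>0$. For a ball $I$ of level $a\le k$, put
\[
 f_I=\sum_{J\subset I}f_J,\qquad
 h_I=|f_I|\Big/\Bigl(\sum_{J\subset I}\|f_J\|_p^2\Bigr)^{1/2},
\]
with $0/0=0$. Rescaling gives $\|h_I\|_p\le D(k-a)$. For $0\le l<d$ let
\[
 B_l(a,b)=\sup\Bigl(\int h_I^{p_l}h_{I'}^{p-p_l}\Bigr)^{1/p}.
\]
The supremum is over all $(f_J)$ and all balls $I,I'$ of levels $a,b\ge1$ that lie
in different classes modulo $\varpi$. By the triangle inequality,
\begin{equation}\label{eq:trivial}
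 B_l(a,b)\le q^{a'-a+b'-b}B_l(a',b')\qquad(a\le a',\ b\le b').
\end{equation}
For $0<\alpha,\beta<1$ put
\[
 \lambda_l(\alpha,\beta)=\limsup_{k\to\infty}k^{-1}\sup_v
 \log_qB_l(\lfloor\alpha k\rfloor,\lfloor\beta k\rfloor).
\]
For $1\le l<d$ let $\varrho_l=(d-l+1)/l$. We claim that, for these $l$,
\begin{gather}
 \lambda_0(\alpha,\beta)\le(1-\beta)\lambda,\qquad
 \lambda-\alpha-\beta\le\lambda_l(\alpha,\beta)\le\lambda,\label{eq:d1}\\
 \lambda_l(\alpha,\beta)\le\frac1{d-l+1}\lambda_{d-l}(\beta,\alpha)
 +\frac{d-l}{d-l+1}\lambda_{l-1}(\alpha,\beta),\label{eq:d2}\\
 \lambda_l(\alpha,\beta)\le\lambda_l(\varrho_l\beta,\beta)
 \qquad\text{if }\alpha\le\varrho_l\beta<1.\label{eq:d3}
\end{gather}

The upper bounds in \eqref{eq:d1} follow from rescaling and H\"older's inequality.
For the lower bound, expand $|\sum f_J|^2$, and group the pairs $J\ne J'$
according to the smallest ball that contains both. Take $L^{p/2}$ norms, rescale,
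and use Cauchy--Schwarz. This bounds $D(k)^2$ by $1$ plus $q$ times the sum of the
values of $B_l(1,1)^2$ at the levels $1,\dots,k$. Now apply \eqref{eq:trivial} and
use $\lambda>0$. Inequality \eqref{eq:d2} is H\"older's inequality, since
\[
 (d-l+1)p_l=(p-p_{d-l})+(d-l)p_{l-1}.
\]

To prove \eqref{eq:d3}, identify $x\in K_v^d$ with the polynomial
$x(t)=x\cdot\Gamma_d(t)$. Take $c\in I$ and $c'\in I'$. Let $V$ be the span,
modulo constants, of the polynomials $(t-c')^j$ with $d-l<j\le d$. In this basis,
the map $x\mapsto(x^{[i]}(c))_{1\le i\le l}$ has an integral matrix. Its
determinant is a unit times $\det\bigl(\binom ji\bigr)$, which is a nonzero
integer by Vandermonde's formula. Suppose that
\begin{equation}\label{eq:step}
 a\le a'\le k,\qquad la'\le\min\{(d-l+1)b,\ (l+1)a\}-c_*,
\end{equation}
with $c_*=c_*(K,d)$ large, and put
\[
 \mathcal P=\{x\in V:\ |x^{[i]}(c)|_v\le q^{la'}\text{ for }1\le i\le l\}.
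\]
On $\mathcal P$ all Taylor coefficients are at most $q^{la'+c_*}$, and those of
orders $1,\dots,d-l$ at $c'$ vanish. Hence $h_{I'}$ is constant on the cosets of
$\mathcal P$.

Let $I''\subset I$ have level $a'$, and write $\xi\in\Theta_{I''}$ as
$\Gamma_d(c)+\sum_j\xi_j\Gamma_d^{[j]}(c)$. Then $|\xi_j|_v\le q^{-ja}$, so
\[
 \psi_v(x\cdot\xi)=\psi_v\Bigl(x(c)+\sum_{j\le l}\xi_jx^{[j]}(c)\Bigr)
 \qquad(x\in\mathcal P).
\]
The vector $(\xi_1,\dots,\xi_l)$ lies in the set $\Theta_{I''-c}$ of degree $l$.
That set is stable under translation by $(\varpi^{la'}\oo)^l$, which is the
Fourier support of $\mathbf 1_{\mathcal P}$. The case of degree $l$ therefore
applies on each coset of $\mathcal P$:
\[
 \|f_I\|_{L^{p_l}(x_0+\mathcal P)}\le q^{o(k)}
 \Bigl(\sum_{I''}\|f_{I''}\|_{L^{p_l}(x_0+\mathcal P)}^2\Bigr)^{1/2}.
\]
Raise this to the power $p_l$, integrate in $x_0$ against $h_{I'}^{p-p_l}$, and
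use Minkowski's inequality. We obtain $B_l(a,b)\le q^{o(k)}B_l(a',b)$, uniformly
in $v$. For fixed $\alpha$ and $\beta$, boundedly many steps \eqref{eq:step} take
$\lfloor\alpha k\rfloor$ to $\varrho_l\beta k-O(1)$. With \eqref{eq:trivial},
this gives \eqref{eq:d3}.

Put $A_0=\lambda$, and for $1\le l<d$ put
\[
 A_l=\liminf_{\beta\to0}\frac{\lambda-\lambda_l(\varrho_l\beta,\beta)}{\beta}.
\]
These numbers are finite by \eqref{eq:d1}. Apply \eqref{eq:d2} with
$\alpha=\varrho_l\beta$, and then \eqref{eq:d3} or \eqref{eq:d1} to the two terms.
This is allowed, as $\varrho_{d-l}\varrho_l\ge1$ and $\varrho_l$ decreases with
$l$. The result is
\[
 A_l\ge\frac1lA_{d-l}+\frac{d-l}{d-l+1}A_{l-1}\qquad(1\le l<d).
\]
When we add these inequalities, $A_1,\dots,A_{d-1}$ cancel. What remains is
$0\ge(1-1/d)\lambda$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:dec}
Let $v\in S$, and let $m$ exceed a large power of $q_v$ depending on $K$. There
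are a probability measure $\mu_v$ on $\{b\in K_v^4:|b_j|_v\le m^5\}$ and a
partition of the unit ball of $K_v$ into $\lesssim m$ cells $J$ of diameter
$\lesssim1/m$ with the following property. Suppose that $|t_y|_v\le1$ and
$|\xi_{y,j}-t_y^j|_v\le m^{-4}$ for $1\le j\le4$ and all $y$ in a finite set. Then
\[
 \Bigl\|\sum_ya_y\psi_v(b\cdot\xi_y)\Bigr\|_{L^{20}(\mu_v)}\lesssim
 m^\delta\Bigl(\sum_J\Bigl\|\sum_{t_y\in J}a_y\psi_v(b\cdot\xi_y)
 \Bigr\|_{L^{20}(\mu_v)}^2\Bigr)^{1/2}+m^{-N}\sum_y|a_y|
\]
for all complex $a_y$. The last term is absent if $v$ is finite.
\end{lemma}

\begin{proof}
For finite $v$, choose $k$ with $q^k\le m<q^{k+1}$. Multiply the sum by the
indicator of the annihilator of $(\varpi^{4k}\oo)^4$, and apply
Proposition~\ref{prop:dec}. For archimedean $v$, multiply by $\varphi(b/r)$ and
apply \eqref{eq:BDG}. Here $|r|_v=m^4$, and $\varphi\ne0$ is a fixed Schwartz
function with $\widehat\varphi$ of compact support. Let $\mu_v$ be the normalized
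restriction of $|\varphi(b/r)|^{20}\,db$ to $|b_j|_v\le m^5$. The tails produce
the last term.
\end{proof}

We now show that $\mathcal U$ produces the phases $\psi_v(b\cdot\xi_y)$. Fix a
large $c_1=c_1(K)$, and put
\[
 \epsilon_v=q_v^{-c_1}\quad(v\text{ finite}),\qquad
 \epsilon_v=q_v^{-c_1}C^{-\delta^2}\quad(v\text{ archimedean}).
\]
The \emph{parameters} of $\sM_P$, $\sD_{a,c}$ and $\sN_b$ are the coefficients of
$P$, the pair $a-1,c$, and the element $b$, respectively. Call an element of
$\mathcal U$ \emph{small} if it is a product of boundedly many generators whose
parameters have size $\lesssim\epsilon_v$ at every place. Here, in
Lemma~\ref{lem:commute}, and in each application of that lemma, the implied
constants depend only on $K$. Thus $c_1$ may be chosen after them.

\begin{lemma}\label{lem:small}
For every class $\BB$ there is a class $\BB'$ with the following property. If
$\mathsf E$ is small and $w\in\BB(H)$, then
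$\mathsf E\cdot w=w+C^{-\delta^2/2}w'$ with $w'\in\BB'(H)$.
\end{lemma}

\begin{proof}
It suffices to treat one generator. As $c_1$ is large, its finite components fix
every element of $\mathcal S_0$ and map into $G(\oo_v)$. So they fix $w$. Its
archimedean parameters have usual absolute value $O(C^{-\delta^2/2})$, and less
than $1/2$. Multiply them by $\sigma\in[0,1]$ to obtain a path $\mathsf E_\sigma$.
The derivative of $\mathsf E_\sigma\cdot w$ has two terms. In one, a differential
operator with polynomial coefficients acts on the values of $w$. In the other,
$w$ is differentiated along $G(K_\infty)$. Both have coefficients
$O(C^{-\delta^2/2})$. The $\mathsf E_\sigma$ are uniformly bounded on Schwartz
space, and they change derivatives along $G(K_\infty)$ and heights by bounded
factors. Now integrate in $\sigma$.
\end{proof}

\begin{lemma}\label{lem:commute}
Fix $v$ and $\ell\ge1$. Let $|s|_v,|\beta|_v\lesssim\ell$ and
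$|\alpha|_v\lesssim\ell^2$, and define an operator at the place $v$ by
\[
 U\phi(s+z)=\psi_v(\alpha z+\beta z^2/2)\,\phi(z).
\]
Each operator $V$ in the table satisfies $VU=\psi_v(\tau)\,U\mathsf E$ with
$\mathsf E$ small.
\[
\begin{array}{l|l|l}
 V\phi(u)&\text{range}&\tau\\ \hline
 \phi(u+b_0)&|b_0|_v\lesssim\epsilon_v/\ell&b_0\alpha\\
 \psi_v(b_1u+b_2u^2)\phi(u)&|b_1|_v\lesssim\epsilon_v,\
   |b_2|_v\lesssim\epsilon_v/\ell&b_1s+b_2s^2\\
 |1+b_3|_v^{1/2}\phi((1+b_3)u)&|b_3|_v\lesssim\epsilon_v/\ell^2&b_3s\alpha\\
 \sN_{b_4}\phi(u)&|b_4|_v\lesssim\epsilon_v/\ell^3&b_4\alpha^2
\end{array}
\]
\end{lemma}

\begin{proof}
In the second row, $\mathsf E$ is multiplication by
$\psi_v((b_1+2b_2s)z+b_2z^2)$.

The first and third rows replace $z$ by $az+c$, where $(a,c)=(1,b_0)$ or
$(1+b_3,b_3s)$. In both cases $|a-1|_v\lesssim\epsilon_v/\ell^2$ and
$|c|_v\lesssim\epsilon_v/\ell$. The phase $\alpha z+\beta z^2/2$ changes by
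\[
 \alpha c+\alpha(a-1)z+\tfrac12\beta\bigl((az+c)^2-z^2\bigr).
\]
Apart from $\alpha c=\tau$, all coefficients here have size $\lesssim\epsilon_v$.

In the last row write $b=b_4$, and assume $b\ne0$. The operator $\sN_b$ commutes
with translations, and
\begin{equation}\label{eq:galilean}
 \sN_b\sM_{\alpha z}\phi(z)=\psi_v(b\alpha^2+\alpha z)\,(\sN_b\phi)(z+2b\alpha).
\end{equation}
Its kernel is $\gamma(b)|2b|_v^{-1/2}\psi_v(-(z-z')^2/4b)$, where the Weil index
$\gamma(b)$ depends only on the square class of $b$ \cite{Weil}. The element
$\nu=1-2b\beta$ is close to $1$, so it is a square. Completing the square in the
kernel gives
\[
 \sN_b\sM_{\beta z^2/2}=\sM_{\beta z^2/2}\,\sM_{b\beta^2z^2/\nu}\,
 \sD_{\nu,0}\,\sN_{b/\nu}.
\]
The last three factors are small. The translation in \eqref{eq:galilean} has size
$\lesssim\epsilon_v/\ell$, so it changes $\beta z^2/2$ by a polynomial with
coefficients of size $\lesssim\epsilon_v$.
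\end{proof}

\section{Square-root cancellation}

\begin{proposition}\label{prop:sqrt}
For every $H\ge1$, every packet sum $F_Y$ of type $\BB(H)$ satisfies
\[
 \|F_Y\|_{20}\lesssim C^{O(\delta)}(L+H)^{1/2}.
\]
\end{proposition}

\begin{proof}
Put $m_v=L_v^\delta$, and call $v$ \emph{deep} if $m_v\ge1/\epsilon_v$. The
product of the $L_v$ over the other places is $\lesssim C^{n\delta}$. For
$0\le\theta\le1$, let $\ell(\theta)$ have component $L_v^\theta$ at the deep
places and $1$ at the others. Let $Q(\theta,\BB)$ be the supremum of
\[
 |\ell(\theta)|^{-1/2}\|F_I\|_{20}
\]
over all packet sums of type $\BB(H)$ on blocks of size $\ell(\theta)$. Suppose
that $6\delta\le\theta\le1-5\delta$ and $|\ell(\theta)|\ge H$. We claim that
\begin{equation}\label{eq:recursion}
 Q(\theta,\BB)\lesssim L^{\delta^2}Q(\theta-\delta,\BB)
 +C^{-\delta^2/2}Q(\theta,\BB')+1 .
\end{equation}

Let $I$ be a block of size $\ell=\ell(\theta)$. Fix a deep place $v$, and drop it
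from the notation for $y$, $T$ and $\eta$. We have
$m_v^6\le\ell_v\le L_v/m_v^5$. Choose $y_0\in I_v$, and put
$\kappa_0=T\eta^3/y_0^3$, so that $|\kappa_0|_v\sim1$. For $y\in I_v$, the
operator $U_{y_0}^{-1}U_y$ at the place $v$ is a unimodular scalar times the
operator $U$ of Lemma~\ref{lem:commute}. Its parameters are
\[
 s=\frac{y-y_0}\eta,\qquad
 \alpha=\eta\,(P_y'-P_{y_0}')(y)=\kappa_0s^2\,\frac{y_0}y,\qquad
 \beta=\eta^2T\Bigl(\frac1{y_0^2}-\frac1{y^2}\Bigr),
\]
and they satisfy the hypotheses of that lemma with $\ell=\ell_v$. Choose
$\lambda\in K_v$ with $\ell_v\le|\lambda|_v\lesssim\ell_v$. For $b\in K_v^4$ with
$|b_j|_v\le m_v^5$, multiply together the last three operators of the table, with
parameters
\[
 \frac{b_1}\lambda,\qquad\frac{b_2}{\lambda^2},\qquad
 \frac{b_3}{\kappa_0\lambda^3},\qquad\frac{b_4}{\kappa_0^2\lambda^4}.
\]
These lie in the stated ranges, since $m_v^5/\ell_v\le\epsilon_v$. Let $V_{v,b}$
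be the conjugate of this product by $U_{y_0}$. Then
$V_{v,b}U_y=\psi_v(b\cdot\xi_y)U_y\mathsf E$ with $\mathsf E$ small, where
\[
 \xi_y=\bigl(t,\ t^2,\ t^3y_0/y,\ t^4y_0^2/y^2\bigr),\qquad t=t_y=s/\lambda .
\]
As $|y_0/y-1|_v\lesssim\ell_v/L_v\le m_v^{-5}$, these frequencies satisfy the
hypotheses of Lemma~\ref{lem:dec} with $m=m_v$.

Now let $b=(b_v)$ run over all deep places at once. Put $V_b=\prod_vV_{v,b_v}$,
$\mu=\prod_v\mu_v$, and
\[
 F_{J,b}=\sum_{y\in J}\psi(b\cdot\xi_y)\,U_y\cdot w_y\qquad(J\subset I).
\]
For fixed $b$ this is again a packet sum of type $\BB(H)$. By
Lemma~\ref{lem:small}, the difference $V_b\cdot F_I-F_{I,b}$ is $C^{-\delta^2/2}$
times a packet sum of type $\BB'(H)$ on $I$. So the invariance
\eqref{eq:invariance} gives, for every $b$ in the support of $\mu$,
\begin{equation}\label{eq:modulate}
 \|F_I\|_{20}\le\|F_{I,b}\|_{20}+C^{-\delta^2/2}Q(\theta,\BB')|\ell|^{1/2}.
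\end{equation}

For fixed $\Lambda$, Lemma~\ref{lem:theta} shows that
\[
 [F_{J,b}]_\Lambda=\Bigl|\sum_{y\in J}a_y\psi(b\cdot\xi_y)\Bigr|,
\]
with numbers $a_y$ independent of $b$ and $J$. They satisfy
$|a_y|\lesssim H^{1/2}$ by Lemma~\ref{lem:cusp}. Apply Lemma~\ref{lem:dec} at
each deep place in turn, and then integrate in $\Lambda$, using Minkowski's
inequality each time. A deep archimedean place has $m_v\ge C^{\delta^2}$, so the
error terms are $\lesssim1$. We obtain
\[
 \Bigl(\int\|F_{I,b}\|_{20}^{20}\,d\mu(b)\Bigr)^{1/20}\lesssim
 L^{\delta^2}\Bigl(\sum_J\sup_b\|F_{J,b}\|_{20}^2\Bigr)^{1/2}+1 .
\]
Here $J$ runs over $\lesssim|\ell(\theta)|/|\ell(\theta-\delta)|$ subsets of $I$.
Each of them splits into $\lesssim1$ blocks of size $\ell(\theta-\delta)$.
Together with \eqref{eq:modulate}, this proves \eqref{eq:recursion}.

Lemma~\ref{lem:cusp}(1) gives $Q(\theta,\BB)\lesssim L$ for every class.
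Substitute \eqref{eq:recursion} into itself $\lceil\delta^{-2}\rceil$ times, and
then use this bound. We find a class $\BB''$, depending only on $\BB$, $K$ and
$\delta$, for which
\begin{equation}\label{eq:recursion2}
 Q(\theta,\BB)\lesssim L^{\delta^2}Q(\theta-\delta,\BB'')+1 .
\end{equation}

Put $\theta_0=1-5\delta$. The set $Y$ splits into $\lesssim C^{O(\delta)}$ blocks
of size $\ell(\theta_0)$. If $|\ell(\theta_0)|\le H$, then Lemma~\ref{lem:cusp}(2)
finishes the proof. Otherwise apply \eqref{eq:recursion2} to
$\theta_0,\theta_0-\delta,\dots$, and stop at the first $\theta_*$ with
$|\ell(\theta_*)|\le H$ or $\theta_*<6\delta$. There are at most $1/\delta$ steps,
so the total loss is $\lesssim L^\delta$.

If $|\ell(\theta_*)|\le H$, then also $|\ell(\theta_*)|\ge HL^{-\delta}$, and we
use Lemma~\ref{lem:cusp}(2). If not, then $H<|\ell(\theta_*)|\le L^{6\delta}$, and
we use Lemma~\ref{lem:cusp}(1). Either way $Q(\theta_*,\cdot)\lesssim C^{O(\delta)}$
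for every class. Hence $Q(\theta_0,\BB)\lesssim C^{O(\delta)}$, as required.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

For $M\in K_S^\times$ put $\Lambda_M=M^{-1}\OO\times M\OO$. Then
$\Lambda_{aM}=d_a\Lambda_M$, where $d_a=\operatorname{diag}(a^{-1},a)$. Normalize
$d^\times a$ so that each $\oo_v^\times$ has mass one, and let
\[
 \mathcal N=\prod_{v\mid\infty}\Omega_v\times
 \prod_{v\in S\text{ finite}}\oo_v^\times .
\]
We first restrict Proposition~\ref{prop:sqrt} to a piece of this diagonal orbit.

\begin{lemma}\label{lem:restrict}
Let $1\lesssim|M|\lesssim C^{1+\delta}$. Every packet sum $F$ of type $\BB(H)$ on
$Y$ satisfies
\[
 \|F\|_M:=\Bigl(\int_{\mathcal N}[F]_{\Lambda_{aM}}^{20}\,d^\times a\Bigr)^{1/20}
 \lesssim C^{3/20+O(\delta)}(L+H)^{1/2}.
\]
\end{lemma}

\begin{proof}
Let $\mathcal Z$ be the set of $z\in K_S^4$ such that, for all $v\in S$,
\[
 |z_1|_v,\ |z_2|_v\le\epsilon_v,\qquad|z_3|_v\le\epsilon_vL_v^{-3},\qquad
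 |z_4|_v\le\epsilon_vL_v^{-6}.
\]
Its measure is $\gtrsim C^{-3-O(\delta)}$. For $z\in\mathcal Z$ put
$V_z=\sD_{1,z_3}\sM_{z_1x+z_2x^2}\sN_{z_4}$.

In the variable $u=x/\eta$, each local component of $U_y$ has the form in
Lemma~\ref{lem:commute}, with
\[
 \ell=L_v,\qquad s=y/\eta,\qquad\alpha=T\eta/y,\qquad\beta=-T\eta^2/y^2 .
\]
The factors of $V_z^{-1}$ become operators from the table, with parameters
\[
 b_0=z_3/\eta,\qquad b_1=-z_1\eta,\qquad b_2=-z_2\eta^2,\qquad b_4=-z_4/\eta^2 .
\]
These are smaller than the lemma requires by a factor $L_v$. So
$|\tau|_v\lesssim\epsilon_v$ in every case, and the scalars are small as well. By
Lemma~\ref{lem:small},
\begin{equation}\label{eq:constant}
 F=V_z^{-1}\cdot F+C^{-\delta^2/2}F'_z ,
\end{equation}
where $F'_z$ is a packet sum of type $\BB'(H)$.

By \eqref{eq:invariance}, $[V_z^{-1}\cdot F]_{\Lambda_{aM}}=[F]_{g\Lambda_M}$,
where $g=g_{V_z}d_a$ is the map
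\[
 p\longmapsto
 \begin{pmatrix}1&0\\2z_2&1\end{pmatrix}
 \begin{pmatrix}1&-2z_4\\0&1\end{pmatrix}d_a\,p+
 \begin{pmatrix}z_3\\z_1\end{pmatrix}.
\]
These are Bruhat coordinates. Thus $(z,a)\mapsto g$ is injective, and
$dg\sim dz\,d^\times a$. Let $\Xi$ be the image of $\mathcal Z\times\mathcal N$.
The multiplicity of $g\mapsto g\Lambda_M$ on $\Xi$ is at most the number of
elements of $\Xi^{-1}\Xi$ that fix $\Lambda_M$.

Write such an element as $p\mapsto(h_{ij})p+(h_1,h_2)$. At each place all its
entries have size $\lesssim1$, and moreover $|h_{12}|_v\lesssim L_v^{-6}$ and
$|h_1|_v\lesssim L_v^{-3}$. Indeed these bounds hold on $\Xi$, and they survive
inversion and multiplication. Since the element fixes $\Lambda_M$, we have
\[
 h_{11},\ h_{22},\ M^2h_{12},\ M^{-2}h_{21},\ Mh_1,\ M^{-1}h_2\in\OO .
\]
By \eqref{eq:count} there are $\lesssim C^{3\delta}$ possibilities. Therefore
\[
 \frac1{\operatorname{vol}\mathcal Z}\int_{\mathcal Z}\|V_z^{-1}\cdot F\|_M^{20}\,dz
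 \lesssim C^{3+O(\delta)}\|F\|_{20}^{20}.
\]
From \eqref{eq:constant} and Proposition~\ref{prop:sqrt} we conclude that
\[
 \|F\|_M\lesssim C^{3/20+O(\delta)}(L+H)^{1/2}+C^{-\delta^2/2}\sup_z\|F'_z\|_M .
\]
Iterate this $\lceil\delta^{-2}\rceil$ times. Finish with the bound $LH^{1/2}$,
which Lemma~\ref{lem:cusp}(1) gives for any packet sum.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Write $\chi$ also for the character $\prod_{v\in S}\chi_v$ of $K_S^\times$. It is
trivial on $\OO^\times$. Since $\OO$ is principal,
\[
 \mathcal L(s)=\sum_{a\in(\OO\setminus\{0\})/\OO^\times}\chi(a)|a|^{-s}
\]
is $L(s,\overline\chi)$ without its Euler factors at $S$. Hence
$|L(1/2,\chi)|\lesssim|\mathcal L(1/2)|$.

For finite $v$ let $W_v$ be the indicator of $\Omega_v$. For archimedean $v$ let
$W_v\ge0$ be a fixed nonzero smooth function, supported within usual distance
$1/20$ of $1$. Put $W=\prod_vW_v$, $\Phi=\chi W$, and
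\[
 \Sigma(M)=|M|^{-1/2}\sum_{a\in\OO}\Phi(a/M).
\]
Then $|\Sigma(M)|=[\Phi]_{\Lambda_M}$ by Lemma~\ref{lem:theta}, and $\Sigma(M)=0$
unless $|M|\gtrsim1$. For $\operatorname{Re}s>1$, unfolding gives
\begin{equation}\label{eq:tate}
 \mathcal L(s)\int W(x)|x|^s\,d^\times x
 =\int_{K_S^\times/\OO^\times}\chi(M)\Sigma(M)|M|^{1/2-s}\,d^\times M .
\end{equation}
The group $K_S^\times/\OO^\times$ is the idele class group modulo
$\prod_{v\notin S}\oo_v^\times$. So it is the product of $\mathbb R_{>0}$ and a
compact group whose volume does not depend on $S$.

Consider the part of \eqref{eq:tate} with $|M|>C^{1+\delta}$. At a finite place,
$\widehat\Phi$ is supported in $|\xi|_v\lesssim L_v^3$. At an archimedean place it
decays rapidly beyond that range. So Poisson summation, \eqref{eq:count} and the
bound $|a|\ge1$ give
\[
 \bigl|\Sigma(M)-|M|^{1/2}\widehat\Phi(0)\bigr|\lesssim|M|^{1/2}(|M|/C)^{-N}.
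\]
This difference contributes an entire function of $s$, which is $\lesssim1$ at
$s=1/2$. The term with $\widehat\Phi(0)$ contributes nothing unless
$\chi=|\cdot|^{it}$. In that case it contributes a constant multiple of
\[
 \widehat\Phi(0)\,\frac{C^{(1+\delta)(1+it-s)}}{s-1-it}.
\]
This too is $\lesssim1$ at $s=1/2$, because then $C\lesssim(1+|t|)^n$ and
$|\widehat\Phi(0)|\lesssim(1+|t|)^{-N}$. We continue \eqref{eq:tate} to $s=1/2$
and average the remaining part over translates by $\mathcal N$. This yields
\begin{equation}\label{eq:reduction}
 |L(1/2,\chi)|\lesssim1+C^\delta\sup_{1\lesssim|M|\lesssim C^{1+\delta}}
 \int_{\mathcal N}[\Phi]_{\Lambda_{aM}}\,d^\times a .
\end{equation}

Next we write $\Phi$ in terms of packet sums. Take a partition of unity
$\sum_{y\in Y}\varphi((x-y)/\eta)=1$ on the support of $W$. Here $\varphi_v$ is
the indicator of $\oo_v$ at a finite place, and a fixed smooth function supported
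in $[-1,1]$ or $[-1,1]^2$ at the others. By \eqref{eq:postnikov},
$\Phi=|\eta|^{1/2}\sum_{y\in Y}U_y\phi_y$, where
\[
 \phi_y(u)=\chi(y)\,\varphi(u)\,W(y+\eta u)\,
 \psi\Bigl(T\sum_{j\ge3}\frac{(-1)^{j-1}}j\Bigl(\frac{\eta u}y\Bigr)^j\Bigr).
\]
We have $|T\eta^3|_v\lesssim1$, with a constant depending only on $K$. So the
$\phi_y$ lie in $\mathcal S_0$ if $c_0$ is large, and their seminorms are bounded
in terms of $K$.

Let $\sum_H\rho_H=1$ be a smooth dyadic partition of $(0,\infty)$, indexed by
$H=1,2,4,\dots$. We take $\rho_1$ equal to $1$ on $(0,2]$ and supported in
$(0,4]$, and $\rho_H$ supported in $[H,4H]$ for $H\ge2$. By the local formula for
the height in Section~2, the symbols
$w_{y,H}(\Lambda)=\rho_H(\hgt\Lambda)\phi_y$ lie in $\BB(H)$, for a class $\BB$
depending only on $K$. With $F^H=\sum_yU_y\cdot w_{y,H}$ we have
\begin{equation}\label{eq:split}
 \Phi=|\eta|^{1/2}\sum_HF^H(\Lambda)\qquad(\Lambda\in X).
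\end{equation}

Let $1\lesssim|M|\lesssim C^{1+\delta}$. We claim that
$\hgt(g_y^{-1}\Lambda_M)\lesssim C^\delta L$ for all $y\in Y$. Take a nonzero
vector $e=(j/M,kM)$ with $j,k\in\OO$, and use \eqref{eq:frame}.
\begin{itemize}
\item If $j=0$, then $\|e\|_y\gtrsim|M|/L\gtrsim1/L$.
\item If $k=0$, then $|e|_{y,v}\sim L_v^2|e_1|_v$. Hence
$\|e\|_y\gtrsim L^2/|M|\gtrsim C^{-\delta}/L$.
\item If $jk\ne0$, we multiply the bounds $|e|_{y,v}\gtrsim L_v|e_1|_v$ and
$|e|_{y,v}\gtrsim L_v^{-2}|e_2|_v$ to get $\|e\|_y^2\gtrsim1/L$.
\end{itemize}
This proves the claim. So on the lattices in \eqref{eq:reduction}, only the terms
with $H\lesssim C^\delta L$ occur in \eqref{eq:split}. As $|\eta|\sim1/L$,
H\"older's inequality and Lemma~\ref{lem:restrict} give
\[
 |L(1/2,\chi)|\lesssim C^{3/20+O(\delta)}.
\]
The implied factor is a power of $R\ll_Kr(\chi)$, with exponent depending only on
$K$ and $\delta$. Since $C\lesssim C(\chi)$, the theorem follows on taking
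$\delta$ small in terms of $n$ and $\varepsilon$.
\end{proof}

\end{document}
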